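\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{{\mathbb Q}} \newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}} \newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}} \newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}} \newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}} \newcommand{\qq}{{\mathfrak q}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Nat}{\operatorname{Nat}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\begin{document}
\title[Hilbert's Tenth Problem for $p$-adic meromorphic functions]
{Hilbert's Tenth Problem for fields of meromorphic functions over
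$p$-adic and other non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a connected normal rigid analytic space over a finite extension
of $\Q_p$, and let $\tau$ be a non-constant meromorphic function on $X$.
We prove that Hilbert's Tenth Problem with coefficients in $\Z[\tau]$ is
undecidable for every field of meromorphic functions on $X$ that contains
$\tau$. This removes the hypothesis of finite generation from the theorem
of Eisentr\"ager and Moret-Bailly on $p$-adic function fields, and reduces
its ring of coefficients to $\Z[\tau]$. We also prove undecidability for
fields of meromorphic functions over every complete non-archimedean field
of characteristic zero that is neither algebraically closed nor real closed.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $R$ be a commutative ring and let $A$ be a finitely generated subring.
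{\em Hilbert's Tenth Problem for $R$ with coefficients in $A$} asks for an
algorithm which decides whether a polynomial over $A$, in any number of
variables, has a zero in $R$. For $R=\Z$ there is no such algorithm, by the
work of Davis, Putnam, Robinson and Matiyasevich (\cite{DPR61,Mat70}). The
same has recently been proved for $\Q$ and for all number fields
(\cite{Ope26,BB26}). For $\Q_p$, on the other hand, the problem with integer
coefficients is decidable (\cite{AK66}).

The study of function fields began with Denef (\cite{Den78}), who treated
rational function fields over formally real fields. Pheidas (\cite{Phe91})
and Videla (\cite{Vi94}) proved undecidability for $\F_q(t)$; see
\cite{ES17,Ex26} for later results in positive characteristic. Kim and
Roush (\cite{KR95}) proved it for $k(t)$, where $k$ is a subfield of a
finite extension of $\Q_p$ and $p$ is odd. Eisentr\"ager
(\cite[Theorem 1.1]{Eis07}) and Moret-Bailly (\cite{MB05}) extended this to
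the function field $\LL$ of any variety of positive dimension over such a
field $k$, with a ring of coefficients that depends on $\LL$. The prime $2$
was reached by Degroote and Demeyer (\cite{DD12}) for rational function
fields. Becher, Daans and Dittmann (\cite{BDD}) treated function fields of
curves over global fields and over many large fields, including the dyadic
local fields, and Daans (\cite{Daa25}) extended this to all large fields $k$
for which $k(\sqrt{-1})$ is not algebraically closed. Demeyer (\cite{Dem09})
had earlier treated certain valued constant fields of residue
characteristic zero.

In characteristic zero these proofs use an elliptic curve whose group of
$\LL$-rational points has rank one, and they use the finite generation of
$\LL$ over $k$ to control the rank. Less is known for analytic functions.
Lipshitz and Pheidas (\cite{LP95}) proved undecidability for the ring of
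$p$-adic entire functions. Vidaux (\cite{Vid03}) proved it for the field of
meromorphic functions on the whole $p$-adic line, in a language with an
extra predicate for vanishing at the origin.

In this paper we show that the theorem of Eisentr\"ager and Moret-Bailly
needs no finiteness hypothesis on $\LL$. It is enough that the elements of
$\LL$ be meromorphic functions on a common domain. We write $\MM(X)$ for the
field of meromorphic functions on a connected normal rigid analytic
space~$X$.

\begin{thm}\label{Theorem}
Let $k$ be a field of characteristic zero which is complete for a nontrivial
non-archimedean absolute value. Let $X$ be a connected normal rigid analytic
space over $k$, let $\tau\in\MM(X)$ be transcendental over $k$, and let $\LL$
be any subfield of $\MM(X)$ containing $\tau$.
\begin{enumerate}
\item If $k$ is a finite extension of $\Q_p$, for any prime $p$, then
Hilbert's Tenth Problem for $\LL$ with coefficients in $\Z[\tau]$ is
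undecidable.
\item If $k$ is neither algebraically closed nor real closed, and
$k\subseteq\LL$, then there are $c_1,\dots,c_m\in k$ such that Hilbert's
Tenth Problem for $\LL$ with coefficients in $\Z[\tau,c_1,\dots,c_m]$ is
undecidable.
\end{enumerate}
\end{thm}

In part (1) the field $\LL$ need not contain $k$. It applies to the
meromorphic functions over $\Q_p$ on a disc, an annulus or the affine line,
and to the fraction fields of $\Z[[\tau]]$ and $\Z_p[[\tau]]$. For algebraic
varieties it gives the following form of \cite[Theorem 1.1]{Eis07}, in which
the ring of coefficients carries no information about the variety.

\begin{cor}\label{algebraic}
Let $k_0$ be a subfield of a finite extension of $\Q_p$, let $\LL$ be a
finitely generated extension of $k_0$, and let $\tau\in\LL$ be any element
which is transcendental over $k_0$. Then Hilbert's Tenth Problem for $\LL$
with coefficients in $\Z[\tau]$ is undecidable.
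\end{cor}

We will deduce part (1) from a theorem that involves only one valuation. It
also covers many infinite algebraic extensions of function fields.

\begin{thm}\label{valued}
Let $\LL$ be a field of characteristic zero with a discrete valuation $v$
whose residue field is finitely generated over $\F_p$. Let $t\in\LL$ be a
unit for $v$ whose residue is transcendental over $\F_p$. Then Hilbert's
Tenth Problem for $\LL$ with coefficients in $\Z[t]$ is undecidable.
\end{thm}

The ring $\Z[\tau]$ in Theorem~\ref{Theorem}(1) cannot be replaced by $\Z$,
because an equation over $\Z$ is solvable in $\Q_p(\tau)$ exactly when it is
solvable in $\Q_p$. The common domain $X$ is needed too. Indeed, the germs at
$0$ of meromorphic functions of $\tau$ over $\Q_p$ form a henselian field with
uniformizer $\tau$ and residue field $\Q_p$, and its theory with a constant
for $\tau$ is decidable by the Ax--Kochen--Ershov theorem. We do not settle
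the two kinds of constant field excluded in part (2). The algebraically closed
case of that statement contains the open problem of $\C(\tau)$.

{\bf Notation:} We have $0\in\N$. A {\em complete field} is a field of
characteristic zero which is complete for a nontrivial non-archimedean
absolute value. Its residue field is denoted by $\tilde k$. A
{\em principal unit} is an element $u$ with $|u-1|<1$.

\subsection{Idea of proof}
We never determine all solutions of our equations in $\LL$. Instead we
construct solutions in a small ring and exclude them in a large one.

\begin{defn}
1. A {\em diophantine condition over $R$} on variables $x_1,\dots,x_n$ is a
finite system of polynomial equations over $R$ in these variables and some
auxiliary unknowns. It {\em holds in $R'\supseteq R$} for given
$x_i\in R'$ if the system can be solved with the auxiliary unknowns in $R'$.

2. Integral domains $R\subseteq R'$ form an {\em undecidable pair} if there
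are a finitely generated subring $A\subseteq R$, a non-recursive set
$S\subseteq\N$, and a computable sequence of finite systems $\Sigma_n$ of
polynomial equations over $A$, such that $\Sigma_n$ has a solution in $R$
when $n\in S$ and has no solution in $R'$ when $n\notin S$.
\end{defn}

In Section~\ref{meromorphic} we reduce to the closed unit disc, where the
Gauss valuation has residue field $\tilde k(z)$. When $\tilde k$ has
characteristic $p$, the undecidability comes from this residue field and no
elliptic curve is needed. The relevant equations are constructed in
Section~\ref{charp}. To use them we must express congruences modulo $p$ by
diophantine conditions. For henselian fields this passage to the residue
field is well known (see \cite{AF17}), but our fields need not be henselian.
In Section~\ref{norms} we replace Hensel's lemma by norm equations which are
already solvable in a rational function field. In residue characteristic
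zero we use Denef's elliptic curve. We show in Section~\ref{elliptic} that,
whatever its rank, its points determine integers modulo the maximal ideal
of $k$. The proofs are completed in Section~\ref{proof}.

\section{Preliminaries}\label{prelim}
Over an integral domain, one of finitely many systems is solvable if and only
if the system of all products of one equation from each is solvable. Over a
field, $x\neq0$ is expressed by $xy=1$. We will use both facts without
comment.

\begin{lem}\label{combine}
Let $(R,R')$ be an undecidable pair with ring of coefficients $A$, and let
$\LL$ be a field with $R\subseteq\LL\subseteq R'$. Let $A_0\subseteq\LL$ be a
finitely generated ring with $A\subseteq\Frac(A_0)$. Suppose that some
non-constant polynomial in one variable over $A_0$ has no root in $\LL$. Then
Hilbert's Tenth Problem for $\LL$ with coefficients in $A_0$ is undecidable.
\end{lem}
\begin{proof}
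The system $\Sigma_n$ is solvable in $\LL$ if and only if $n\in S$. After
clearing denominators its coefficients lie in $A_0$. The given polynomial
homogenizes to a binary form $H$ with no nontrivial zero in $\LL$. Repeatedly
replacing two equations $G_1=G_2=0$ by $H(G_1,G_2)=0$ leaves one equation.
\end{proof}

\begin{lem}\label{restrict}
Let $R\subseteq R_1\subseteq R'$ be integral domains, with $R_1$ free of
finite rank over $R$. If $(R_1,R')$ is an undecidable pair, then so is
$(R,R')$.
\end{lem}
\begin{proof}
Expand the unknowns and the equations of $\Sigma_n$ in a basis of $R_1$ over
$R$. The new systems are computable. Their coefficients lie in the ring
generated by the structure constants of $R_1$ and by the coordinates of $1$
and of the generators of $A$. A solution of $\Sigma_n$ in $R_1$ gives a
solution of the new system in $R$. A solution of the new system in $R'$ gives
a solution of $\Sigma_n$ in $R'\otimes_RR_1$, and multiplication maps this
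ring to $R'$.
\end{proof}

\section{Fields of meromorphic functions}\label{meromorphic}
Let $k$ be a complete field. We write $k\langle t_1,\dots,t_d\rangle$ for the
ring of power series converging on the closed unit polydisc (see
\cite{BGR}). The Gauss norm $|f|$ of a series is the maximum of the absolute
values of its coefficients. It extends to an absolute value on the fraction
field, with residue field $\tilde k(z_1,\dots,z_d)$, where $z_i$ is the
residue of $t_i$. For $d=1$ we write $t$ and $z$, and we put
\[
\MM_k:=\Frac(k\langle t\rangle)\subseteq k((t)).
\]

\begin{prop}\label{disc}
Let $X$ and $\tau$ be as in Theorem~\ref{Theorem}. There are a finite
extension $k'/k$ and a $k$-embedding
$\MM(X)\hookrightarrow\Frac(k'\langle t_1,\dots,t_d\rangle)$ under which
$\tau=c+bt_1$, with $b,c\in k'$ and $b\neq0$. The field $k'$ may be replaced
by any finite extension.
\end{prop}
\begin{proof}
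Choose a smooth point of $X$ at which $\tau$ is holomorphic, and let $k'$ be
its residue field. A $k'$-rational point of $X_{k'}$ above it has a polydisc
neighborhood on which $\tau$ is holomorphic. Restriction to this polydisc is
injective on the field $\MM(X)$. The restriction of $\tau$ is not in $k'$,
since $\tau$ is transcendental over $k$. As the characteristic is zero,
$d\tau$ is nonzero at some $k'$-point of the polydisc. Let $c$ be the value
of $\tau$ there. By the inverse function theorem, $\tau-c$ is the first
coordinate on a smaller polydisc around that point. Now rescale the
coordinates. The last assertion is clear.
\end{proof}

\begin{lem}\label{specialize}
If a system of equations over $k(t_1)$ has a solution in
$\Frac(k\langle t_1,\dots,t_d\rangle)$, then it has a solution in
$\Frac(k\langle t_1\rangle)$.
\end{lem}
\begin{proof}
Write the solution with a common denominator $f\neq0$. There is a $k$-point
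$(b_1,\dots,b_d)$ of the unit polydisc at which $f$ does not vanish.
Substitute $b_i$ for $t_i$, for $i\geq2$.
\end{proof}

\section{Equations in characteristic $p$}\label{charp}
Undecidability for $F(z)$, with $F$ any field of characteristic $p$, is proved
in \cite{Ex26}, and many other function fields are covered by \cite{ES17}.
We need systems with two further properties. They must be solvable in
$\F_p[z]$ whenever they are solvable at all, and they must satisfy
Lemma~\ref{lifting} below. So we construct them here, following the outline
of Pheidas' proof in \cite{Phe91}.

Let $E$ be a function field in one variable, of genus $\gamma$, over an
algebraically closed field $F$ of characteristic $p$. Let $\ord$ be the
normalized valuation of a place of $E/F$, and let $z\in E$ satisfy
$\ord(z)=1$.

\subsection{Powers of Frobenius}
Fix an odd prime $\ell\neq p$ so large that
\begin{equation}\label{large}
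p^\ell-p-4\gamma-4>2(\ell+1)p^{\ell/2}.
\end{equation}
Let $\PP$ be the set of monic irreducible polynomials of degree $\ell$ over
$\F_p$. Let $\Fr(x,y)$ be the system
\[
w_P^\ell=P(x)^{\ell-1}P(y)\qquad(P\in\PP),
\]
with auxiliary unknowns $w_P$. The following lemma is a variant of Pasten's
definition of Frobenius orbits (\cite{Pas17}).

\begin{lem}\label{frobenius}
\begin{enumerate}
\item If $x\in\F_p[z]$ and $q\equiv1\pmod\ell$ is a power of $p$, then
$\Fr(x,x^q)$ holds in $\F_p[z]$.
\item If $\Fr(x,y)$ holds in $E$ and $x,y$ are not both in $F$, then
$y=x^{p^s}$ for some $s\in\Z$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $w_P=P(x)^{(q+\ell-1)/\ell}$.

(2) Write $x=x_0^{p^a}$ and $y=y_0^{p^b}$, where each of $x_0,y_0$ is constant
or separating. If $P(x_0)P(y_0)\neq0$, then at every place the order of
$P(x_0)$ is divisible by $\ell$ if and only if that of $P(y_0)$ is. We use
only this symmetric property, so we may assume that
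$d:=\deg x_0\geq\deg y_0$. Then $d\geq1$.

Consider the places $\qq$ which are simple zeros of $x_0-c$ for some
$c\in\F_{p^\ell}\setminus\F_p$. The different of $E/F(x_0)$ has degree
$2\gamma-2+2d$, and a place of ramification index $e\geq2$ contributes at
least $e/2$ to it. Hence the number of such places $\qq$ is at least
\[
(p^\ell-p)d-2(2\gamma-2+2d)\geq(p^\ell-p-4\gamma-4)d.
\]
Given $\qq$, let $P\in\PP$ be the minimal polynomial of $c$. Either
$P(y_0)=0$, or the order of $P(y_0)$ at $\qq$ is prime to $\ell$. All poles of
$P(y_0)$ have order divisible by $\ell$, so in both cases $y_0(\qq)$ is a root
of $P$. Therefore $\qq$ is a zero of one of the $\ell+1$ functions
\[
y_0-x_0^{p^j},\qquad x_0-y_0^{p^j}\qquad(0\leq j<\ell/2).
\]
Each of these has degree at most $2p^{\ell/2}d$. By (\ref{large}), one of them
is identically zero.
\end{proof}

\subsection{Elements of nonnegative order}
Consider the system consisting of $\Fr(z,y)$ and the two equations
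\begin{gather}
\sum_{j=0}^{p-1}z^jA_j^p=(z-y)^{p-1}A_0,\label{eqA}\\
z\sum_{j=0}^{p^2-1}z^jB_j^{p^2}=A_0.\label{eqB}
\end{gather}
We call it a {\em block}, and we call $B_{p+1}$ its {\em output}. For
$y\neq z$, equation (\ref{eqA}) defines a wound unipotent group of the kind
studied by Oesterl\'e (\cite{Oes84}). Related groups with many polynomial
points appear in \cite{AV96}.

Let $\Int(x)$ consist of two blocks in separate unknowns, with outputs $b$
and $b'$, together with
\begin{equation}\label{eqC}
\prod_{j=0}^{p-1}(c-z^j)=0,\qquad x=c\,b\,(b')^p.
\end{equation}
Finally, let $\Nat(x)$ consist of $\Int(x)$, $\Int(x')$, $\Fr(z,y')$ and
$xx'=y'$.

\begin{lem}\label{nat}
\begin{enumerate}
\item For every $n\in\N$, $\Nat(z^n)$ holds in $\F_p[z]$.
\item If $\Nat(x)$ holds in $E$, then $x\neq0$ and $\ord(x)\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Call $m=\sum m_ip^i\in\N$ {\em sparse} if its base $p$ digits $m_i$ vanish
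for all even $i$. We first solve a block with output $z^m$, for $m$ sparse.
Put $\kappa=1+p+p^2m$. Choose $q=p^s\equiv1\pmod\ell$ with $q>p^2\kappa$, and
let $y=z^q$. Let $I$ be the set of positive integers congruent modulo $q-1$ to
$p^j\kappa$ for some $j$, and put
\[
\theta=\sum_{i\in I}z^i=\frac{Q}{1-z^{q-1}},\qquad
Q=\sum_{i\in I,\ i<q-1}z^i.
\]
Since $(z-y)\theta=zQ$ is a polynomial, we can write
$(z-y)^p\theta=\sum_{j<p}z^jA_j^p$ with $A_j\in\F_p[z]$. Then
$(A_0/(z-y))^p$ is the sum of those terms of $\theta$ whose exponent is
divisible by $p$. This sum is $\theta^p$, because $i\in I$ if and only if
$pi\in I$. So $A_0=(z-y)\theta=zQ$, and (\ref{eqA}) holds.

Write $Q=\sum_{j<p^2}z^jB_j^{p^2}$ with $B_j\in\F_p[z]$. This gives
(\ref{eqB}). The exponents in $Q$ are obtained by permuting the $s$ digits of
$\kappa$ cyclically. The two lowest digits of $\kappa$ are its only pair of
cyclically adjacent nonzero digits. Hence $\kappa$ is the only exponent in $Q$
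congruent to $1+p$ modulo $p^2$, and $B_{p+1}=z^m$.

Every $n\in\N$ has the form $j+m+pm'$ with $0\leq j<p$ and $m,m'$ sparse. So
$\Int(z^n)$ holds in $\F_p[z]$ for all $n$. For $\Nat(z^n)$ take $y'=z^q$ and
$x'=z^{q-n}$, where $q\geq n$ is a power of $p$ with $q\equiv1\pmod\ell$.

(2) By Lemma~\ref{frobenius}, $\Fr(z,y)$ implies $y=z^{p^s}$, and $s\geq0$
because $\ord(z)=1$. In particular $xx'=y'\neq0$.

Now consider a block. The nonzero terms on the left of (\ref{eqA}) have orders
which are distinct modulo $p$. So if $A_0\neq0$, then
\[
(p-1)\ord(z-y)+\ord(A_0)\leq p\,\ord(A_0),
\]
which gives $\ord(A_0)\geq\ord(z-y)\geq1$. The nonzero terms on the left of
(\ref{eqB}) also have distinct orders. Therefore $j+p^2\ord(B_j)\geq0$ for all
$j$, and so $\ord(B_j)\geq0$. Now (\ref{eqC}) gives $\ord(x)\geq0$.
\end{proof}

\subsection{The standard systems}
For $n,n'\in\N$ write $n\mid_pn'$ if $n'=p^sn$ for some $s\in\N$. Pheidas
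(\cite{Phe87}, see also \cite{Phe91}) proved that the positive existential
theory of $\langle\N;0,1,+,\mid_p\rangle$ is undecidable.

A positive existential sentence $\varphi$ in this language can be rewritten
effectively as a finite disjunction of statements, each asserting the
solvability of a list of conditions
\[
n_i=1,\qquad n_i+n_{i'}=n_{i''},\qquad n_i\mid_pn_{i'}.
\]
With each condition $n_i\mid_pn_{i'}$ we include the redundant condition
$n_i\leq n_{i'}$, written as a sum with a new unknown. For each $n_i$ introduce
an unknown $x_i$ subject to $\Nat(x_i)$. Translate the three kinds of
condition into
\[
x_i=z,\qquad x_ix_{i'}=x_{i''},\qquad
\Fr(x_i^{p^j},x_{i'})\text{ for some }0\leq j<\ell-1.
\]
Listing the possible choices of the $j$'s, we obtain finitely many systems of
equations over $\F_p[z]$. We call them the {\em standard systems} of $\varphi$.

\begin{prop}\label{standard}
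If $\varphi$ is true, then one of its standard systems has a solution in
$\F_p[z]$. If one of them has a solution in $E$, then $\varphi$ is true.
\end{prop}
\begin{proof}
Given a solution $(n_i)$, take $x_i=z^{n_i}$. Use Lemmas~\ref{frobenius}(1)
and~\ref{nat}(1), and the congruence $p^{\ell-1}\equiv1\pmod\ell$.

Conversely, given a solution in $E$, put $n_i=\ord(x_i)$. This lies in $\N$ by
Lemma~\ref{nat}(2). The first two kinds of condition clearly hold. For the
third, Lemma~\ref{frobenius}(2) gives $n_{i'}=p^sn_i$ with $s\in\Z$, and this
is also true if $x_i$ and $x_{i'}$ are both constant. Since $n_i\leq n_{i'}$,
we may take $s\geq0$.
\end{proof}

\begin{cor}\label{residuepair}
Let $E_0$ be a finitely generated field of characteristic $p$, and let
$z_0\in E_0$ be transcendental over $\F_p$. Then $(\F_p[z_0],E_0)$ is an
undecidable pair.
\end{cor}
\begin{proof}
Extend $z_0$ to a transcendence basis, and let $F$ be the algebraic closure of
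the field generated by the other elements of the basis. A compositum $E=E_0F$
is finite over $F(z_0)$. Write $z_0=z_1^{p^r}$ with $z_1$ separating in $E$.
Choose $c\in\overline{\F}_p$ such that $z=z_1-c$ has a simple zero. By
Proposition~\ref{standard}, $(\F_p[z],E)$ is an undecidable pair, and hence so
is $(\F_p[c,z_1],E)$. The ring $\F_p[c,z_1]$ is free of finite rank over
$\F_p[z_0]$. By Lemma~\ref{restrict}, $(\F_p[z_0],E)$ is an undecidable pair,
and $E_0\subseteq E$.
\end{proof}

\subsection{Approximate solutions}\label{approx}
Let $k$ be a complete field of residue characteristic $p$. We apply the above
to $E=F(z)$, where $F$ is an algebraic closure of $\tilde k$. Fix a monic lift
to $\Z$ of each $P\in\PP$, and denote it by $P$ again. If $G=0$ is an equation
of a standard system, let $\widehat G$ be the polynomial over $\Z[t]$ obtained
from its displayed form by using these lifts and writing $t$ for $z$. The next
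lemma shows that approximate solutions are automatically integral.

\begin{lem}\label{lifting}
\begin{enumerate}
\item Let $P\in\PP$ and $w,y\in\MM_k$. If
$|w^\ell-P(t)^{\ell-1}P(y)|<\max(1,|y|)^\ell$, then $|y|\leq1$.
\item Let $\Sigma$ be a standard system. If a tuple $\mathbf x$ in $\MM_k$
satisfies $|\widehat G(\mathbf x)|<1$ for all $G\in\Sigma$, then $\Sigma$ has a
solution in $\tilde k(z)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $|y|>1$, then $(w/y)^\ell$ has residue $P(z)^{\ell-1}$. This is not an
$\ell$-th power in $\tilde k(z)$, because $P$ is separable.

(2) It suffices to show that every entry of $\mathbf x$ is integral, that is,
has norm at most $1$. By (1) this is true for each unknown $y$ which is subject
to $\Fr(z,y)$. Next let $\mu=\max_j|A_j|$ in some block. The form
$\sum_{j<p}z^jX_j^p$ has no nontrivial zero in $\tilde k(z)$, so the lifted
left side of (\ref{eqA}) has norm $\mu^p$. The right side has norm at most
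$\mu$. Hence $\mu\leq1$. The same argument applied to (\ref{eqB}) shows that
the $B_j$ are integral.

The remaining unknowns are those called $c$ and $x$ in (\ref{eqC}), and the
$w_P$. Taken in this order, each is a root modulo the maximal ideal of a monic
polynomial with integral coefficients. So they are integral too.
\end{proof}

\section{Norm forms over rational function fields}\label{norms}
We now construct three diophantine conditions, one for each case of the proof.
The idea of arranging the zeros of a rational function so that a symbol has no
residues goes back, in this subject, to Kim and Roush (\cite{KR95}). Central
simple algebras are also used to define valuations in \cite{Daa25}. The facts
about symbols that we need are stated in the appendix.

\subsection{Reduced norms over $\Q(t)$}
Let $p$ be a prime and let $\lambda$ be an odd prime. By Chebotarev's theorem
there is a prime $N\neq p$ such that $N\equiv1\pmod\lambda$ and $p$ is not a
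$\lambda$-th power modulo $N$. Let $K$ be the subfield of degree $\lambda$ of
the $N$-th cyclotomic field. Then $p$ is inert in $K$, and $K/\Q$ is tamely
ramified at $N$ and unramified elsewhere. Let $\chi\in H^1(\Q,\Z/\lambda)$ be a
character defining $K$. Put $g=t/(t-1)$, and let $D=(\chi,g)$ be the
corresponding cyclic algebra of degree $\lambda$ over $\Q(t)$.

\begin{lem}\label{reduced}
Every $f\in1+Nt(t-1)\Z[t]$ is a reduced norm from $D$.
\end{lem}
\begin{proof}
By Proposition~\ref{MS} we must show that $\alpha=\chi\cup(g)\cup(f)$ vanishes
in $H^3(\Q(t),\mu_\lambda^{\otimes2})$. In the completions at $t=0$ and $t=1$
the function $f$ is a $\lambda$-th power, so $\alpha$ vanishes there. By
Proposition~\ref{faddeev}, it remains to check the residue of $\alpha$ at each
root $\xi$ of $f$. This residue is a multiple of the class of $(\chi,g(\xi))$
in the Brauer group of $\Q(\xi)$.

Let $w$ be a finite place of $\Q(\xi)$. If $\xi$ is integral at $w$, then the
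equation $f(\xi)=0$ shows that $N$, $\xi$ and $\xi-1$ are units at $w$. So
$\chi$ is unramified at $w$ and $g(\xi)$ is a unit. If $\xi$ is not integral at
$w$, then $g(\xi)$ is a principal unit, and $\chi$ is at most tamely ramified.
In both cases $g(\xi)$ is a local norm. The archimedean places contribute
nothing, since $\lambda$ is odd. By the Albert--Brauer--Hasse--Noether
theorem, $(\chi,g(\xi))$ is split.
\end{proof}

\begin{prop}\label{condition1}
Let $\LL,v,t$ be as in Theorem~\ref{valued}. There is a diophantine condition
$\Phi_1(x)$ over $\Q(t)$ with the following properties.
\begin{enumerate}
\item If $x\in\Z[t]$, then $\Phi_1(x)$ holds in $\Q(t)$.
\item If $\Phi_1(x)$ holds in $\LL$, then $v(x)\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Normalize $v$ to have value group $\Z$. Let $E_0$ be the residue field and $z$
the residue of $t$. The field $E_0$ has some finite degree $n$ over a purely
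transcendental field $\F_p(z,z_2,\dots,z_d)$. Choose an odd prime
$\lambda>\max(n,v(p))$, and let $N$ and $D$ be as above. Let $\Phi_1(x)$ say
that
\[
f=1+Np\,t(t-1)x^\lambda
\]
is a value of the reduced norm form of $D$. Then (1) follows from
Lemma~\ref{reduced}.

Since $p$ is inert in $K$ and $v(g)=0$, the algebra $D\otimes\LL$ extends to an
Azumaya algebra over the valuation ring of $v$. Its reduction is the cyclic
algebra $\overline D$ over $E_0$ defined by $\F_{p^\lambda}/\F_p$ and
$z/(z-1)$. Over $\F_p(z,z_2,\dots,z_d)$ this algebra has a nonzero residue at
$z=0$. As $\lambda\nmid n$, it is still nonsplit over $E_0$, and so it is a
division algebra. Thus the reduced norm form of $D\otimes\LL$ has anisotropic
reduction, and its nonzero values have valuation in $\lambda\Z$. But if
$v(x)<0$, then $v(f)=v(p)+\lambda v(x)\notin\lambda\Z$. This proves (2).
\end{proof}

\subsection{Norms over complete fields}
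We say that a complete field $k$ satisfies {\em Hypothesis $(\mathcal K)$} if,
for some prime $\lambda$, it contains the $\lambda$-th roots of unity and an
element $a$ which is not a $\lambda$-th power. The prime $\lambda$ may equal
the residue characteristic. We scale $a$ so that $|a|\leq1$.

\begin{lem}\label{kummer}
If $k$ is a complete field which is neither algebraically closed nor real
closed, then every finite extension $k'$ of $k$ has a finite extension
satisfying $(\mathcal K)$.
\end{lem}
\begin{proof}
By the Artin--Schreier theorem, $k'$ has a nontrivial finite Galois extension.
Take the fixed field of a subgroup of prime order $\lambda$, and adjoin the
$\lambda$-th roots of unity. The resulting field has a cyclic extension of
degree $\lambda$, so Kummer theory provides $a$.
\end{proof}

\begin{prop}\label{condition2}
Let $k$ satisfy $(\mathcal K)$ and have residue characteristic $p>0$. There is
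a diophantine condition $\Phi_2(Y,U)$ over $k(t)$ with the following
properties.
\begin{enumerate}
\item If $Y\in p\Z[t]$ and $m\in\N$ is at least $\deg Y$, then $\Phi_2(Y,t^m)$
holds in $k(t)$.
\item If $\Phi_2(Y,U)$ holds in $\MM_k$, then $|Y|<\max(1,|U|)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $k_1=k(a^{1/\lambda})$. Choose $n\geq1$ with $|p|^n<|a\lambda^2|$, and put
$Z=Y^{\lambda n}/p$ and $W=tU^n$. Let $\Phi_2(Y,U)$ say that both
\[
f_0=W^\lambda-a+Z\qquad\text{and}\qquad f_1=W^\lambda-a+tZ
\]
are values of the norm form of $k_1/k$.

(1) Here $Z\in p^n\Z[t]$ and $\deg(tZ)<\deg(W^\lambda)$. So each $f_i$ is monic
with integral coefficients. A root $\xi$ of $f_i$ therefore satisfies
$|\xi|\leq1$, and
\[
W(\xi)^\lambda=a(1-\eta),\qquad\text{where }|\eta|=|\xi^iZ(\xi)/a|<|\lambda|^2.
\]
By Hensel's lemma, $1-\eta$ is a $\lambda$-th power in $k(\xi)$. Hence
$k_1\subseteq k(\xi)$, and the minimal polynomial of $\xi$ over $k$ is the norm
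of its minimal polynomial over $k_1$. So $f_i$ is a norm from $k_1[t]$.

(2) For a nonzero series $h=\sum h_it^i\in k_1\langle t\rangle$, let $\nu(h)$ be
the least $i$ with $|h_i|=|h|$. This is the order at $z=0$ of the residue of a
constant multiple of $h$. Hence $\nu$ extends to a homomorphism
$\MM_{k_1}^*\to\Z$ which vanishes on principal units. It is invariant under the
Galois group of $k_1/k$. Since $\MM_{k_1}=\MM_k\otimes_kk_1$, every nonzero
value $f$ of the norm form over $\MM_k$ has $\nu(f)\in\lambda\Z$.

Suppose that $|Y|\geq\max(1,|U|)$. Then
$|Z|>\max(1,|U|)^{\lambda n}\geq|W^\lambda-a|$. So $\nu(f_0)=\nu(Z)$ and
$\nu(f_1)=\nu(Z)+1$, and $f_0,f_1$ cannot both be norms.
\end{proof}

\begin{prop}\label{condition3}
Let $k$ satisfy $(\mathcal K)$ and have residue characteristic zero. There is a
diophantine condition $\Phi_3(x)$ over $k(t)$ with the following properties.
\begin{enumerate}
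\item If $x\in\Q(t)$ vanishes at $t=0$, then $\Phi_3(x)$ holds in $k(t)$.
\item If $\Phi_3(x)$ holds in $k((t))$, then $x\in tk[[t]]$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $\delta\in k$ with $0<|\delta|<1$, and put $g=(t+a\delta)/(t+\delta)$. Let
$\Phi_3(x)$ say that $f=1+x^\lambda/t$ is a value of the norm form of
$k(t)(g^{1/\lambda})/k(t)$.

(1) We have $f\in\Q(t)$ and $f(0)=1$, so $f=\prod_\xi(1-t/\xi)^{n_\xi}$ with
nonzero algebraic numbers $\xi$. The absolute value is trivial on $\Q$, so
$|\xi|=1$. It follows that all $g(\xi)$, as well as $f(-\delta)$ and
$f(-a\delta)$, are principal units. By Hensel's lemma they are $\lambda$-th
powers in $k(\xi)$ and in $k$, respectively. So the symbol $(g)\cup(f)$ has no
residues on the affine line. It vanishes in the completion at $t=\infty$,
because $g(\infty)=1$. By Proposition~\ref{faddeev} it is zero, and by
Proposition~\ref{MS} the function $f$ is a norm.

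(2) In $k((t))$ the element $g/a$ is a $\lambda$-th power. So $g^{1/\lambda}$
generates an unramified extension of degree $\lambda$, and nonzero norms have
$t$-adic order divisible by $\lambda$. If $\ord_t(x)\leq0$, then
$\ord_t(f)=\lambda\ord_t(x)-1$, so $f$ is not a norm.
\end{proof}

\section{Elliptic curve setup}\label{elliptic}
In this section $k$ is a complete field of residue characteristic zero. Put
$h(x)=x^3+x+1$. The elliptic curve $C:y^2=h(x)$ has non-integral
$j$-invariant, so it has no complex multiplication. Let $T=1/t$, and consider
Denef's twist
\[
\EE:\ h(T)y^2=h(x),\qquad P_1=(T,1)\in\EE(\Q(t)).
\]
For every field $F$ of characteristic zero, $P_1$ has infinite order and
generates $\EE(F(t))$ modulo $2$-torsion (\cite[Lemma 3.1]{Den78}).

Let $u^2=t$. The map $(x,y)\mapsto(x,y\sqrt{h(T)})$ identifies $\EE(k((t)))$
with the group of points of $C(k((u)))$ which are negated by $u\mapsto-u$. At
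$u=0$ such a point reduces to a $2$-torsion point. Let $\EE^0$ be the subgroup
of points reducing to $\mathbf O$. Its nonzero points are those with
$\ord_t(x)<0$, and it contains $P_1$ and $2\EE(k((t)))$.

For $Q=(x,y)\in\EE^0$ put $\psi(Q)=x/(Ty)$, and put $\psi(\mathbf O)=0$. Then
\begin{equation}\label{psi}
\psi(Q)^2=\frac{1}{tx}\cdot\frac{h(T)/T^3}{h(x)/x^3},
\end{equation}
and the last factor lies in $1+tk[[t]]$. So $\psi(Q)\in k[[t]]$. Let
$\psi_0(Q)$ be its constant term. The parameter $x/(y\sqrt{h(T)})$ of the formal
group of $C$ is congruent to $\psi_0(Q)u$ modulo $u^2$, for a suitable choice
of the square root. Hence $\psi_0:\EE^0\to k$ is a homomorphism, and
$\psi_0(nP_1)=n$, as in \cite[Lemma 3.2]{Den78}.

\begin{prop}\label{integers}
For every $Q\in\EE(\MM_k)$ there is an integer $n$ such that
$|\psi_0(2Q)-2n|<1$.
\end{prop}
\begin{proof}
The curve $\EE$ has good reduction for the Gauss norm. By Denef's theorem over
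$\tilde k$, there is an $n$ such that $R=2Q-2nP_1$ reduces to $\mathbf O$ for
this norm. We have $R\in\EE^0$, and we must show that $|\psi_0(R)|<1$. We may
assume that $R=(x,y)\neq\mathbf O$. Then $|x|>1$.

We claim that $x$ has no zero $\xi\in\overline k$ with $|\xi|<1$. Suppose that
it has one. To prove the claim we may make finite extensions of $k$, so assume
$\xi\in k$. For $0<r\leq1$, let $|\cdot|_r$ be the Gauss norm of the disc
$|t-\xi|\leq r$. The function $r\mapsto|x|_r$ is continuous and piecewise of
the form $|c|r^i$ with $c\in k^*$ and $i\in\Z$. It tends to $0$ with $r$, and it
exceeds $1$ at $r=1$. Let $r<1$ be the least radius with $|x|_r=1$. Just below
$r$ the exponent $i$ is positive, so after extending $k$ we have $r=|b|$ with
$b\in k$.

Let $z'$ be the residue of $(t-\xi)/b$ for $|\cdot|_r$. The residue
$\bar x\in\tilde k(z')$ of $x$ has a zero of order $i$ at $z'=0$, so it is not
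constant. Now
\[
h(x)=t(1+t^2+t^3)(y/t^2)^2.
\]
The factor $1+t^2+t^3$ has residue $1$. The factor $t$ is a constant times an
element whose residue is a nonzero polynomial $l(z')$ of degree at most one.
After a further extension of $k$, this constant is a square. Then $h(\bar x)$
is $l(z')$ times a square. So $C$ has a non-constant point over the field
$\tilde k(z',\sqrt{l(z')})$, which has genus zero. This contradiction proves the
claim.

Write $x=f_1/f_2$ with $f_1,f_2$ coprime in the principal ideal domain
$k\langle t\rangle$. By the claim, $f_1$ has no zero in the open unit disc, so
$|f_1(0)|=|f_1|$. Hence $1/x$ is a power series in $t$ whose coefficients have
absolute value at most $|f_2|/|f_1|<1$. By (\ref{psi}), its coefficient of $t$
is $\psi_0(R)^2$.
\end{proof}

\section{Proof of main theorem}\label{proof}
\subsection{Proof for $p$-adic fields}
\begin{proof}[{\bf Proof of Theorem~\ref{valued}}]
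Let $E_0$ be the residue field of $v$ and let $z$ be the residue of $t$. By
Corollary~\ref{residuepair}, $(\F_p[z],E_0)$ is an undecidable pair. Let $S$ and
$\Sigma_n$ be as in the definition. Lift each equation $G$ of $\Sigma_n$ to a
polynomial $\widehat G$ over $\Z[t]$. Let $\Sigma_n'$ consist of the conditions
\[
\widehat G(\mathbf x)=p\,y_G,\qquad\Phi_1(y_G)\qquad(G\in\Sigma_n),
\]
together with $\Phi_1(x_i)$ for every entry $x_i$ of $\mathbf x$.

If $n\in S$, lift a solution of $\Sigma_n$ from $\F_p[z]$ to $\Z[t]$. Then all
$y_G$ lie in $\Z[t]$, and $\Sigma_n'$ is solvable in $\Q(t)$ by
Proposition~\ref{condition1}(1). Conversely, in a solution of $\Sigma_n'$ in
$\LL$, all $x_i$ and $y_G$ are integral by Proposition~\ref{condition1}(2). The
residues of the $x_i$ then solve $\Sigma_n$ in $E_0$, so $n\in S$.

Thus $(\Q(t),\LL)$ is an undecidable pair. For $\lambda>v(p)$ the polynomial
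$x^\lambda-p$ has no root in $\LL$. Now apply Lemma~\ref{combine} with
$A_0=\Z[t]$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{Theorem}(1)}]
Embed $\LL$ as in Proposition~\ref{disc}, and let $v$ be the restriction of the
Gauss valuation. It is discrete. Its residue field is a subfield of
$\tilde{k'}(z_1,\dots,z_d)$, and is therefore finitely generated over $\F_p$.

The algebraic numbers in $k'$ are dense. So we can choose $b_0,c_0\in k'$,
algebraic over $\Q$, with $|b-b_0|<|b|$ and $|c-c_0|<|b|$. The element
$(\tau-c_0)/b_0$ is algebraic over $\Q(\tau)$ and has residue $z_1$. Hence the
residue field of $\Q(\tau)$ is not algebraic over $\F_p$. Apply
Theorem~\ref{valued} to an element $t\in\Q(\tau)$ with transcendental residue,
and clear denominators.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{algebraic}}]
Let $k\supseteq k_0$ be finite over $\Q_p$, and extend $\tau$ to a
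transcendence basis $\tau,\tau_2,\dots,\tau_n$ of $\LL/k_0$. A compositum of
$\LL$ and $k(\tau,\tau_2,\dots,\tau_n)$ over $k_0(\tau,\tau_2,\dots,\tau_n)$ is
the function field of a smooth connected $k$-variety. Apply
Theorem~\ref{Theorem}(1) to its analytification.
\end{proof}

\subsection{Generalization to other complete fields}
\begin{thm}\label{special}
If $k$ satisfies Hypothesis $(\mathcal K)$, then $(k(t),\MM_k)$ is an
undecidable pair.
\end{thm}
\begin{proof}
Suppose first that $k$ has residue characteristic $p>0$. We use the notation
of Section~\ref{approx}. Fix $P\in\PP$, take new unknowns $y_0,w_0$, and put
\[
Y_0=w_0^\ell-P(t)^{\ell-1}P(y_0),\qquad U=t^{\ell^2}y_0^\ell.
\]
For a standard system $\Sigma$, let $\Sigma'$ consist of the conditions
\[
\Phi_2(Y_0,U),\qquad\Phi_2(\widehat G(\mathbf x),U)\quad(G\in\Sigma).
\]

Assume that $\Sigma$ has a solution in $\F_p[z]$, and lift it to a tuple
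$\mathbf x$ in $\Z[t]$. Then $\widehat G(\mathbf x)\in p\Z[t]$ for all $G$.
Choose a power $q\equiv1\pmod\ell$ of $p$ which exceeds the degrees of these
polynomials. Put $y_0=t^q$ and $w_0=P(t)^{(q+\ell-1)/\ell}$. Then
$U=t^{\ell q+\ell^2}$, and
\[
Y_0=P(t)^{\ell-1}\bigl(P(t)^q-P(t^q)\bigr)
\]
lies in $p\Z[t]$ and has degree at most $\ell(q+\ell-1)$. By
Proposition~\ref{condition2}(1), $\Sigma'$ is solvable in $k(t)$.

Conversely, take a solution of $\Sigma'$ in $\MM_k$. By
Proposition~\ref{condition2}(2) we have $|Y_0|<\max(1,|y_0|)^\ell$. So
$|y_0|\leq1$ by Lemma~\ref{lifting}(1), and hence $|U|\leq1$. Applying
Proposition~\ref{condition2}(2) again gives $|\widehat G(\mathbf x)|<1$ for all
$G\in\Sigma$. By Lemma~\ref{lifting}(2), $\Sigma$ has a solution in
$\tilde k(z)$.

To a sentence $\varphi$ we attach the disjunction of the systems $\Sigma'$,
where $\Sigma$ runs over its standard systems. By Proposition~\ref{standard},
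this is solvable in $k(t)$ if $\varphi$ is true, and is not solvable in $\MM_k$
if $\varphi$ is false.

Now suppose that $k$ has residue characteristic zero. Let $\Psi(s)$ be the
following diophantine condition: either $s=0$, or there are affine points $Q$
and $(x,y)$ of $\EE$ with $(x,y)=2Q$, $y\neq0$ and $2Tys=x$. For $n\in\Z$ the
function $s_n=\psi(2nP_1)/2$ satisfies $\Psi$ in $\Q(t)$ and has value $n$ at
$t=0$. By Proposition~\ref{integers}, if $\Psi(s)$ holds in $\MM_k$, then
$s\in k[[t]]$ and $|s(0)-n|<1$ for some $n\in\Z$.

To a polynomial $H\in\Z[X_1,\dots,X_r]$ we attach the system
\[
\Psi(x_1),\ \dots,\ \Psi(x_r),\qquad\Phi_3(H(x_1,\dots,x_r)).
\]
If $H(n_1,\dots,n_r)=0$, then $x_i=s_{n_i}$ gives a solution in $k(t)$, by
Proposition~\ref{condition3}(1). Conversely, a solution in $\MM_k$ satisfies
$H(x_1(0),\dots,x_r(0))=0$, by Proposition~\ref{condition3}(2). So
$|H(n_1,\dots,n_r)|<1$ for some integers $n_i$. The absolute value is trivial
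on $\Z$, and therefore $H(n_1,\dots,n_r)=0$. The theorem now follows from the
undecidability of Hilbert's Tenth Problem for $\Z$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{Theorem}(2)}]
Embed $\LL$ in $R'=\Frac(k'\langle t_1,\dots,t_d\rangle)$ as in
Proposition~\ref{disc}. By Lemma~\ref{kummer} we may assume that $k'$ satisfies
$(\mathcal K)$. We have $k'(t_1)=k'(\tau)$. So $(k'(\tau),R')$ is an undecidable
pair, by Theorem~\ref{special} and Lemma~\ref{specialize}. By
Lemma~\ref{restrict}, so is $(k(\tau),R')$. Let $A\subseteq k(\tau)$ be its ring
of coefficients.

Let $f$ be the minimal polynomial of $c$ over $k$. Then $f(\tau)$ has a simple
zero along $t_1=0$, so $x^2-f(\tau)$ has no root in $\LL$. Let $c_1,\dots,c_m$
be the coefficients of $f$ and of the numerators and denominators of the
generators of $A$. Now apply Lemma~\ref{combine} with
$A_0=\Z[\tau,c_1,\dots,c_m]$.
\end{proof}

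\begin{rem}
For the full field $\MM_k$ of the closed disc, in residue characteristic $p>0$,
Hypothesis $(\mathcal K)$ is not needed. Replace $\Phi_2(Y,U)$ by the condition
that $1+t(Y^2/p)^\ell$ be an $\ell$-th power. For $Y\in p\Z[t]$ this holds in
$k\langle t\rangle$, by the binomial series. It fails in $\MM_k$ when
$|Y|\geq1$, because $z$ is not an $\ell$-th power in $\tilde k(z)$. So Hilbert's
Tenth Problem with coefficients in $\Z[t]$ is also undecidable for
$\Frac(\C_p\langle t\rangle)$. The roots used here need not be rational
functions, so the argument does not apply to $\C_p(t)$.
\end{rem}

\section{Appendix}
We state here the results from Galois cohomology that were used in
Section~\ref{norms}. Let $F$ be a field of characteristic zero and let
$\lambda$ be a prime. For $f\in F^*$, let $(f)\in H^1(F,\mu_\lambda)$ be its
Kummer class.

\begin{prop}\label{faddeev}
If a class in $H^n(F(t),\mu_\lambda^{\otimes j})$ has residue zero at every
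closed point of the affine line, then it comes from
$H^n(F,\mu_\lambda^{\otimes j})$. If it also vanishes in the completion at some
$F$-rational point of the projective line, then it is zero.
\end{prop}
\begin{proof}
The first statement is part of Faddeev's exact sequence
(\cite[Section 6.9]{GS}). The second follows because
$H^n(F,\mu_\lambda^{\otimes j})$ injects into
$H^n(F((t)),\mu_\lambda^{\otimes j})$.
\end{proof}

\begin{prop}\label{MS}
Let $f\in F^*$.
\begin{enumerate}
\item Suppose that $\mu_\lambda\subseteq F$ and that $g\in F^*$ is not a
$\lambda$-th power. Then $f$ is a norm from $F(g^{1/\lambda})$ if and only if
$(g)\cup(f)=0$ in $H^2(F,\mu_\lambda^{\otimes2})$.
\item Let $D$ be a central simple algebra of degree $\lambda$ over $F$, with
class $[D]\in H^2(F,\mu_\lambda)$. Then $f$ is a reduced norm from $D$ if and
only if $[D]\cup(f)=0$ in $H^3(F,\mu_\lambda^{\otimes2})$.
\end{enumerate}
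\end{prop}
\begin{proof}
For (1) see \cite[Section 4.7]{GS}. Part (2) is due to Merkurjev and Suslin
(\cite[Theorem 12.2]{MS82}).
\end{proof}

\begin{thebibliography}{DPR61}
\bibitem[AF17]{AF17} S.~Anscombe and A.~Fehm, {\em Characterizing diophantine
henselian valuation rings and valuation ideals}, Proc. London Math. Soc.
{\bf 115} (2017).
\bibitem[AK66]{AK66} J.~Ax and S.~Kochen, {\em Diophantine problems over local
fields III. Decidable fields}, Ann. of Math. {\bf 83} (1966).
\bibitem[AV96]{AV96} D.~Abramovich and J.~F.~Voloch, {\em Lang's conjectures,
fibered powers, and uniformity}, New York J. Math. {\bf 2} (1996).
\bibitem[BB26]{BB26} M.~Bhargava and A.~Burungale, {\em Hilbert's tenth problem
over number fields}, arXiv:2612.08971.
\bibitem[BDD]{BDD} K.~J.~Becher, N.~Daans and P.~Dittmann, {\em Uniform
existential definitions of valuations in function fields in one variable},
arXiv:2311.06044.
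\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, {\em Non-Archimedean
analysis}, Springer, 1984.
\bibitem[Daa25]{Daa25} N.~Daans, {\em Existentially defining valuations in
function fields over large fields}, arXiv:2512.04896.
\bibitem[DD12]{DD12} C.~Degroote and J.~Demeyer, {\em Hilbert's Tenth Problem
for rational function fields over $p$-adic fields}, J. Algebra {\bf 361} (2012).
\bibitem[Dem09]{Dem09} J.~Demeyer, {\em Hilbert's Tenth Problem for function
fields over valued fields in characteristic zero}, arXiv:0902.0247.
\bibitem[Den78]{Den78} J.~Denef, {\em The Diophantine problem for polynomial
rings and fields of rational functions}, Trans. Amer. Math. Soc. {\bf 242}
(1978).
\bibitem[DPR61]{DPR61} M.~Davis, H.~Putnam and J.~Robinson, {\em The decision
problem for exponential diophantine equations}, Ann. of Math. {\bf 74} (1961).
\bibitem[Eis07]{Eis07} K.~Eisentr\"ager, {\em Hilbert's Tenth Problem for
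function fields of varieties over number fields and $p$-adic fields},
J. Algebra {\bf 310} (2007).
\bibitem[ES17]{ES17} K.~Eisentr\"ager and A.~Shlapentokh, {\em Hilbert's Tenth
Problem over function fields of positive characteristic not containing the
algebraic closure of a finite field}, J. Eur. Math. Soc. {\bf 19} (2017).
\bibitem[Ex26]{Ex26} {\em Existential definability in $\F_p(t)$}, preprint,
arXiv:2612.11560.
\bibitem[GS]{GS} P.~Gille and T.~Szamuely, {\em Central simple algebras and
Galois cohomology}, Cambridge University Press, 2006.
\bibitem[KR95]{KR95} K.~H.~Kim and F.~W.~Roush, {\em Diophantine unsolvability
over $p$-adic function fields}, J. Algebra {\bf 176} (1995).
\bibitem[LP95]{LP95} L.~Lipshitz and T.~Pheidas, {\em An analogue of Hilbert's
tenth problem for $p$-adic entire functions}, J. Symbolic Logic {\bf 60} (1995).
\bibitem[Mat70]{Mat70} Yu.~Matiyasevich, {\em The Diophantineness of enumerable
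sets}, Dokl. Akad. Nauk SSSR {\bf 191} (1970).
\bibitem[MB05]{MB05} L.~Moret-Bailly, {\em Elliptic curves and Hilbert's tenth
problem for algebraic function fields over real and $p$-adic fields},
J. Reine Angew. Math. {\bf 587} (2005).
\bibitem[MS82]{MS82} A.~S.~Merkurjev and A.~A.~Suslin, {\em $K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk
SSSR Ser. Mat. {\bf 46} (1982).
\bibitem[Oes84]{Oes84} J.~Oesterl\'e, {\em Nombres de Tamagawa et groupes
unipotents en caract\'eristique $p$}, Invent. Math. {\bf 78} (1984).
\bibitem[Ope26]{Ope26} OpenAI, {\em Hilbert's tenth problem over the rational
numbers}, preprint, 2026.
\bibitem[Pas17]{Pas17} H.~Pasten, {\em Definability of Frobenius orbits and a
result on rational distance sets}, Monatsh. Math. {\bf 182} (2017).
\bibitem[Phe87]{Phe87} T.~Pheidas, {\em An undecidability result for power
series rings of positive characteristic}, Proc. Amer. Math. Soc. {\bf 99}
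(1987).
\bibitem[Phe91]{Phe91} T.~Pheidas, {\em Hilbert's tenth problem for fields of
rational functions over finite fields}, Invent. Math. {\bf 103} (1991).
\bibitem[Vi94]{Vi94} C.~R.~Videla, {\em Hilbert's tenth problem for rational
function fields in characteristic $2$}, Proc. Amer. Math. Soc. {\bf 120}
(1994).
\bibitem[Vid03]{Vid03} X.~Vidaux, {\em An analogue of Hilbert's 10th problem for
fields of meromorphic functions over non-Archimedean valued fields},
J. Number Theory {\bf 101} (2003).
\end{thebibliography}

\end{document}
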